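# Local Minima of the Triangle Density and the Phases of the Edge–Triangle Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the triangle density, restricted to graph limits of given edge density, has no local minima other than the global ones. We also prove that the entropy of graphs with given edge and triangle densities is continuous. Away from the boundary and the Erdős–Rényi curve, it is real-analytic outside a locally finite union of analytic arcs and points.

## 1 Introduction

By Mantel's theorem, a large graph of edge density $e>1/2$ contains triangles. The Erdős–Rademacher problem asks how many. Given $e\in(0,1)$, there is a unique way to split a unit mass into parts $c,\dots,c,c'$ with $0<c'\le c$ so that the corresponding complete multipartite graph has edge density $e$. Let $h(e)$ be its triangle density, and put $h(0)=0$, $h(1)=1$.

Razborov [Raz08] proved that $h(e)$ is the smallest possible triangle density. Nikiforov [Nik11] and Reiher [Rei16] treated larger cliques. Pikhurko and Razborov [PR17] showed that every almost extremal graph is close to one obtained from this construction by replacing the subgraph on the last two parts with a triangle-free graph of the same size. See [KLPS20] for the extension to cliques and [LPS20] for exact results.

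These theorems concern global minima. Our first result says that a graph which is not almost extremal can always be improved by a small change.

**Theorem 1.1.** *For every $\varepsilon>0$ there are $\delta>0$ and $n_0$ with the following property. Let $G$ have $n\ge n_0$ vertices, $e\binom n2$ edges and at least $(h(e)+\varepsilon)\binom n3$ triangles. Then, by changing at most $\varepsilon\binom n2$ adjacencies, one can keep the number of edges and decrease the number of triangles by at least $\delta\binom n3$.*

The proof does not use Razborov's theorem and gives a new proof of it.

The paper [PR17] points to a broader problem: to understand graph limits with *any* given edge and triangle densities. The feasible pairs form the region
$$\mathcal R=\{(e,t):0\le e\le1,\ h(e)\le t\le e^{3/2}\}.$$
Let $H(w)=-w\log w-(1-w)\log(1-w)$. The *entropy* of a graphon $W$ is $S(W)=\iint H(W)$. Let $s(e,t)$ be the maximum of $S$ over graphons with densities $(e,t)$, and call a graphon attaining it a *maximizer*. By [CV11, RS13], $s(e,t)$ is the exponential growth rate of the number of graphs with densities near $(e,t)$, and almost all such graphs resemble a maximizer.

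Kenyon, Radin, Ren and Sadun [KRRS17b] conjectured, on the basis of simulations, that $\mathcal R$ splits along curves into *phases*, in each of which the maximizer is a unique step function varying analytically. Such a description has been proved near parts of the Erdős–Rényi curve $t=e^3$ [KRRS18, NRS23], near a segment of the line $e=1/2$ [NRS24], and near the boundary of $\mathcal R$ [RS24]. The step structure of maximizers is also studied in [KRRS17a, ARW26]. We obtain the analytic part of the picture throughout
$$\mathcal R^\circ=\{(e,t)\in\operatorname{int}\mathcal R:t\ne e^3\}.$$

**Theorem 1.2.** *The function $s$ is continuous on $\mathcal R$. Every closed rectangle in $\mathcal R^\circ$ can be partitioned into finitely many points, real-analytic arcs and open sets so that $s$ is real-analytic on each piece. Moreover, on each piece one can choose a maximizer that is a step function whose step sizes and values are real-analytic in $(e,t)$.*

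The theorem falls short of the full conjecture in two respects. We do not prove that the maximizer is unique on the open pieces. We also do not exclude that pieces accumulate at the curve $t=e^3$ or at the boundary.

The two theorems are linked. A local minimum of the triangle density inside $\mathcal R$ could carry a jump of $s$. More generally, Radin and Sadun [RS24] left open whether $\mathcal R^\circ$ contains *singular* maximizers, at which the two densities cannot be varied independently. The lemma behind Theorem 1.1 rules these out.

Our first-order conditions are those of Razborov's differential method [Raz07]; with entropy, they appear in [RS24]. The main new ingredient is the second variation in the vertex measure, which has boundedly many positive directions. The use of analyticity and compactness to bound the number of steps goes back to the work on stars in [KRRS17a]. The continuation of a kernel in Section 5 is in the spirit of Calabi [Cal53].

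Section 2 states the limit version of Theorem 1.1 and derives Theorem 1.1 from it. Section 3 contains the structural lemmas. The limit version is proved in Section 4 and Theorem 1.2 in Section 5.

## 2 Graph Limits

We use the theory of graphons from [Lov12]. A graphon $W$ is defined on a standard probability space $\Omega$, and $|P|$ denotes the measure of a set $P$. Its edge and triangle densities are $e(W)$ and $t(W)$. We regard kernels as operators and write $M(\varphi,\psi)=\langle\varphi,M\psi\rangle$. Put
$$f_x=W(x,\cdot),\qquad d(x)=\int f_x,\qquad k(x,y)=\langle f_x,f_y\rangle,\qquad \tau(x)=W(f_x,f_x).$$
We call $f_x$ a *row*. A set $P$ is *independent* if $W=0$ a.e. on $P\times P$. Null sets are usually ignored.

Let $\delta_1$ be the $L^1$-distance minimized over relabelings. Call $W$ a *local minimizer* if $t(W')\ge t(W)$ for every $W'$ that is sufficiently $\delta_1$-close to $W$ and has $e(W')=e(W)$.

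**Theorem 2.1.** *Every local minimizer $W$ satisfies $t(W)=h(e(W))$.*

Let us derive Theorem 1.1. If it fails for some $\varepsilon$, take counterexamples $G_n$ with $\delta\to0$ and order tending to infinity. After relabeling and passing to a subsequence, they converge in the cut norm to a graphon $W$ with $t(W)\ge h(e(W))+\varepsilon$. Theorem 2.1 gives $W'$ with the same edge density, $t(W')<t(W)$ and $\|W-W'\|_1<\varepsilon$.

Independently delete each edge of $G_n$ with probability $(W-W')_+/W$ and add each non-edge with probability $(W'-W)_+/(1-W)$, these functions being averaged over the cell of the pair. Multiplication by a fixed bounded function preserves cut-norm convergence of uniformly bounded kernels. So the new graphs converge to $W'$, and the proportion of changed pairs tends to $\|W-W'\|_1$. After changing a vanishing proportion of further pairs, the number of edges is restored. This is a contradiction.

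We use three kinds of perturbation, all small in $\delta_1$: changing the values of $W$, changing the measure, and moving a little mass to a new class of vertices with a prescribed row. If $W$ is replaced by $W+\varepsilon U$ and the measure is multiplied by $1+\varepsilon\varphi$, where $\int\varphi=0$, then up to $O(\varepsilon^3)$ the densities change by
$$\begin{aligned}
\Delta e&=\varepsilon\Big(2\langle\varphi,d\rangle+\iint U\Big)+\varepsilon^2\big(W(\varphi,\varphi)+2U(\varphi,1)\big),\\
\tfrac13\Delta t&=\varepsilon\big(\langle\varphi,\tau\rangle+\langle U,k\rangle\big)+\varepsilon^2\big((W\!\cdot k)(\varphi,\varphi)+2(U\!\cdot k)(\varphi,1)+\operatorname{tr}(WU^2)+\langle U,T\varphi\rangle\big).
\end{aligned}\tag{2.1}$$
Here the dot is the pointwise product and $T\varphi=\int\varphi(z)\,f_z\otimes f_z\,dz$.

We call $W$ a *join* if $\Omega$ splits into at least two sets of positive measure, called *factors*, with $W=1$ between different factors. Let the $i$-th factor have measure $y_i$, and let $E_i$ and $T_i$ be the edge and triangle integrals inside it, not normalized. Then
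$$e=1-\sum_i(y_i^2-E_i),\qquad t=3e-2+\sum_i(2y_i^3-3y_iE_i+T_i).\tag{2.2}$$
The entropy is additive over factors. So each factor of a local minimizer, or of a maximizer, is again one after its measure is normalized.

## 3 Stationary Graphons

Fix a real $\lambda$ and put
$$\Lambda(W)=t(W)-3\lambda e(W),\qquad \Psi(f)=2\lambda\int f-W(f,f),\qquad K=(\lambda-k)_+ .$$
Write $K_x=K(x,\cdot)$. A pair with $k=\lambda$ is a *threshold pair*, and it is a *threshold edge* if also $W>0$.

A pair $(\varphi,U)$ of bounded functions, with $U$ symmetric, is *admissible* if:

- $\int\varphi=0$ and $2\langle\varphi,d\rangle+\iint U=0$;
- $U$ is supported on threshold pairs, with $U\ge0$ where $W=0$ and $U\le0$ where $W=1$;
- for some $\delta>0$, $U=0$ where $0<W<\delta$ or $1-\delta<W<1$.

Consider the following conditions.

**(C1)** $W=1$ a.e. on $\{k<\lambda\}$, and $W=0$ a.e. on $\{k>\lambda\}$.

**(C2)** Almost every row maximizes $\Psi$ over all $f:\Omega\to[0,1]$.

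**(C3)** $K(\varphi,\varphi)\le\operatorname{tr}(WU^2)+\langle U,T\varphi\rangle$ for every admissible pair.

Moving mass $\varepsilon$ from vertices with row $f_x$ to new vertices with row $f$ changes $\Lambda$ by $3\varepsilon(\Psi(f_x)-\Psi(f))+O(\varepsilon^2)$. Thus (C1) and (C2) say that $\Lambda$ cannot be decreased to first order. Given these two conditions, (2.1) shows that an admissible perturbation changes $\Lambda$ by
$$3\varepsilon^2\big(\operatorname{tr}(WU^2)+\langle U,T\varphi\rangle-K(\varphi,\varphi)\big)+O(\varepsilon^3).$$
So (C3) is the second-order condition.

Points and pairs are *typical* if they avoid the relevant null sets. In particular, every $L^2$-neighborhood of a typical row contains the rows of a set of positive measure. Since $d$, $k$ and $K$ depend continuously on the rows, inequalities for quadratic forms built from them extend from bounded functions $\varphi$ to finitely supported signed measures on typical points.

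Let
$$L=\{x:k(x,x)>\lambda\},\qquad F=\{0<W<1\},\qquad F_x=\{y:0<f_x(y)<1\}.$$
Using small balls of rows, we can cover $L$ by countably many sets $P$ with $k>\lambda$ on $P\times P$. By (C1), these sets are independent. By (C2), $W$ is positive semidefinite on $L^2(F_x)$ for typical $x$. This form vanishes at the indicator of each $P\cap F_x$, so that indicator lies in its null space. Hence
$$W=0\quad\text{a.e. on }(F_x\cap L)\times F_x.\tag{3.1}$$

**Lemma 3.1.** *If $0<\lambda<1$ and (C1), (C2) hold, then $W$ is constant, or $W$ is a join, or $|L|=1$.*

**Proof.** Take a typical $x\notin L$, and let $N=\{f_x=1\}$ and $B=F_x\setminus L$. For $y\in B$ we have $k(x,y)=\lambda$, so $\|f_x-f_y\|^2\le0$ and $f_y=f_x$.

Suppose that $|B|>0$. Then $f_x$ is constant on $B$ by symmetry, and $F_x=B$ by (3.1). Also $|N|<k(x,x)=\lambda$. A point $y\notin N\cup B$ would have $f_y=0$ on $B$, so $k(x,y)\le|N|<\lambda$, contrary to (C1). Hence $\Omega=N\cup B$, and $W$ is constant or a join.

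Suppose that $|B|=0$. Then $F_x$ is independent by (3.1). If $|F_x|>0$, then a typical $y\in F_x$ gives $\lambda=k(x,y)\le|N|<k(x,x)\le\lambda$, which is absurd. So $f_x=1_N$ and $|N|\le\lambda$. For $y\notin N$ we now have $\lambda\le k(x,y)=\int_Nf_y\le|N|\le\lambda$. Thus $|N|=\lambda$ and $f_y=1$ on $N$, so $W$ is a join. ∎

**Lemma 3.2.** *Let $0<\lambda<1$, let (C1)–(C3) hold, and let $|L|=1$. Suppose that $d$ is not constant, or that the triangles containing two threshold edges have density zero. Then $W$ is a join.*

**Proof.** Note that $K(x,x)=0$ for typical $x$.

**Case 1.** *The threshold pairs have positive measure.*

Take a typical threshold pair $(x,y)$ and put $q=f_xf_y$. Let $P$ and $P'$ be the sets of points whose rows are very close to $f_x$ and $f_y$ respectively. They are disjoint and independent, and $q=0$ on both; accordingly we set $q(x)=q(y)=0$.

Choose a symmetric $U_0\ge0$ of integral $1$, supported on threshold pairs between $P$ and $P'$. We can arrange that on its support $W=0$, or $W=1$, or $W$ is bounded away from $0$ and $1$. Then $\operatorname{tr}(WU_0^2)=0$. For every bounded $\varphi$ of mean zero, one of the pairs $\pm(\varphi,-2\langle\varphi,d\rangle U_0)$ is admissible. Applying (C3) and shrinking $P$ and $P'$, we obtain
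$$Q(\varphi):=K(\varphi,\varphi)+2\langle\varphi,d\rangle\langle\varphi,q\rangle\le0 .$$
Treating $q(z)$ as an additional coordinate of the row, we extend this to finitely supported measures of total mass zero.

A vector at which a semidefinite form vanishes lies in its null space. Applying this to $\delta_z-\delta_{z'}$ gives the following.

(†) If $K(z,z')=0$ and $(d(z)-d(z'))(q(z)-q(z'))=0$, then the function
$$K_z-K_{z'}+(d(z)-d(z'))\,q+(q(z)-q(z'))\,d$$
is constant.

Let $Y=\{q=0\}$. For $z,z'\in Y$, the constant in (†) is zero, as we see by evaluating at $z$. We have $K(x,y)=0$, and each $z\in Y$ has $K(z,x)=0$ or $K(z,y)=0$ by (C1). Therefore
$$K_z-K_x=(d(x)-d(z))\,q\qquad\text{for typical }z\in Y.\tag{3.2}$$
Evaluating first at $x$ and then on $Y$ shows that $K=0$ on $Y\times Y$.

Let $A=Y\cap\{f_x>0\}$. All pairs $(x,u)$ with $u\in A$ are threshold edges. We claim that $A$ is independent. This is immediate under the second alternative in the hypothesis. So let $d$ be non-constant, and suppose that $W(u,u')>0$ for typical $u,u'\in A$.

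Apply the preceding argument to the threshold pair $(x,u)$, with $q'=f_xf_u$. Note that $q'(u')>0$. Its version of (3.2), taken with $z=u$ and evaluated at $u'$, gives $d(u)=d(x)$. Symmetrically $d(u')=d(x)$, and so $K_{u'}=K_x$ by (3.2). Now (†) for $q'$ and the points $u',x$ says that $q'(u')\,d$ is constant. This contradiction proves the claim.

If $|F|>0$, choose $(x,y)$ in $F$. By (3.1), $f_x=0$ on $F_y$ and $f_y=0$ on $F_x$. So, whether or not $|F|>0$, we have $q=1_C$, where $C=\Omega\setminus Y$ and $|C|=k(x,y)=\lambda$.

The function $1_C$ is obtained from $f_x$ by setting it to zero on $A$. Since $A$ is independent and $k(x,\cdot)=\lambda$ on $A$, this does not change $\Psi$. Hence $1_C$ maximizes $\Psi$, which forces $\int_Cf_z\ge\lambda=|C|$ for a.e. $z\in Y$. Thus $W=1$ on $C\times Y$.

**Case 2.** *The threshold pairs form a null set.*

Now typical rows are the indicators of the sets $N(x)=\{K_x>0\}$. By (C3), the form $K$ is negative semidefinite on $\{1,d\}^\perp$. So it has at most two positive directions, and at most one on measures of total mass zero.

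No $N(x)$ is properly contained in another $N(y)$. Indeed, $u\in N(y)\setminus N(x)$ would give $\lambda>k(y,u)\ge k(x,u)\ge\lambda$.

Next, there are no three typical points with distinct rows on which $K$ vanishes identically. Suppose otherwise. Every measure $\nu$ on these points that annihilates $1$ and $d$ lies in the null space of $K$ restricted to $\{1,d\}^\perp$. So $K\nu\in\operatorname{span}\{1,d\}$, and $K\nu$ vanishes at the three points.

- If $d$ is not constant on the triple, this gives $K\nu=0$.
- If it is, such measures form a plane, which $K$ maps into a line.

Either way $K\nu=0$ for some $\nu\ne0$ of total mass zero. So one of the three functions $K_x$ is a convex combination of the others. This gives an inclusion between two of the neighborhoods, a contradiction.

In particular, each set in our countable cover of $L$ carries at most two typical rows. So $W$ is a blow-up of a countable vertex-weighted graph $G$, with $k<\lambda$ on edges and $k>\lambda$ on non-edges. The complement $\bar G$ is triangle-free.

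Suppose that $\bar G$ has an induced path $abcz$. Put $\nu_1=\delta_a-\delta_b$, $\nu_2=\delta_c-\delta_b$ and $\nu_3=\delta_c-\delta_z$. Then $K(\nu_i,\nu_i)=0$ for each $i$, while $K(\nu_1,\nu_2)=K(a,c)>0$ and $K(\nu_2,\nu_3)=K(b,z)>0$. If $K(\nu_1,\nu_3)<0$, the Gram matrix has trace zero and negative determinant. It then has two positive eigenvalues, which is impossible. Using $\lambda<k(b,c)$, we get
$$0\le K(\nu_1,\nu_3)=\lambda-k(a,c)-k(b,z)+k(a,z)<-\langle f_a-f_b,\ f_c-f_z\rangle .$$
So some vertex $v$ has exactly the neighbors $\{a,z\}$, or exactly the neighbors $\{b,c\}$, among these four vertices in $G$.

In the first case $vbc$ is a triangle of $\bar G$. In the second, the five vertices induce a $5$-cycle in $G$. The matrix of $K$ on this cycle has positive determinant and vanishes on a coordinate plane. So it has at least two eigenvalues of each sign and an even number of negative ones. Hence it has three positive eigenvalues, which is again impossible.

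Thus $\bar G$ has no triangle and no induced path on four vertices. If it is connected, it is a single vertex or a complete bipartite graph. In either case some non-adjacent pair has $k=0<\lambda$, contrary to (C1). So $\bar G$ is disconnected and $W$ is a join. ∎

We record one more consequence of (C1). Between two factors of measures $y$ and $y'$ we have $1-y-y'\le k\le\lambda$. So, if $\lambda<1$, the number of factors in any decomposition is bounded. Hence:

(‡) $W$ has a decomposition into finitely many factors (possibly one), none of which is a join.

## 4 Proof of Theorem 2.1

Let $W$ be a local minimizer. By Mantel's theorem we may assume that $t(W)>0$ and $e(W)<1$.

Consider the first-order changes $(\dot e,\dot t)$ produced by mixing $W$ with another graphon and by moving mass to new vertices. These operations can be combined, so the changes form a convex cone. It contains vectors with $\dot e$ of either sign. It contains no vector with $\dot e=0>\dot t$, because an error $O(\varepsilon^2)$ in $e$ can be removed at cost $O(\varepsilon^2)$ in $t$.

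Hence $\dot t\ge3\lambda\dot e$ on the cone for some $\lambda$, which gives (C1) and (C2). We have $\lambda>0$ since $t(W)>0$, and $\lambda<1$ since $e(W)<1$.

**Claim 4.1.** *Every local minimizer with $t(W)>0$ and $e(W)<1$ is a join.*

**Proof.** A constant $p\in(0,1)$ is not a local minimizer. Indeed, if $\psi=\pm1$ has mean zero, then
$$e(p-\gamma\,\psi\otimes\psi)=p,\qquad t(p-\gamma\,\psi\otimes\psi)=p^3-\gamma^3.\tag{4.1}$$
So by Lemma 3.1 we may assume that $|L|=1$.

Suppose that $d$ is not constant. After an admissible perturbation we can restore $e$ by a change of measure of size $O(\varepsilon^2)$. By (C2), this changes $\Lambda$ by $O(\varepsilon^3)$. So (C3) holds, and Lemma 3.2 applies.

Suppose that $d$ is constant and $W$ is not a join. By (C2), $\tau$ is constant too. We make an arbitrarily small change that preserves $e$, $t$ and the set $\{W=1\}$, and makes the degree non-constant. The result is a local minimizer that is not a join, contrary to the previous case.

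If some independent set does not have a.e. equal rows, redistribute the measure inside it. Both densities are linear in this change, so they are preserved. The degrees stay the same on that set, and for a suitable redistribution they change elsewhere.

Otherwise $W$ is a countable step function with independent steps, positive between distinct steps. It is neither zero nor a join, so $0<W<1$ between some two steps $P$ and $P'$. Add $\varepsilon(\psi\otimes1_{P'}+1_{P'}\otimes\psi)$, where $\psi\neq0$ is bounded, supported on $P$ and of mean zero. The kernel $k$ is constant on $P\times P'$, and no triangle has two edges there. So this change has the required properties. ∎

By (‡) and Claim 4.1, $W$ is a join of finitely many triangle-free factors.

We next observe that every $\delta_1$-neighborhood of a triangle-free graphon $V$ of edge density $a\in(0,1/2]$ contains triangle-free graphons of all densities in $[0,1/2]$ sufficiently close to $a$. To lower the density, scale $V$. To raise it when $a<1/2$, there are three cases.

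- If $V$ is not $\{0,1\}$-valued, increase it on its support.
- If its degree is not constant, change the measure.
- Otherwise, move mass $\eta$ to clones of each end of a typical edge, as in [PR17, Lemma 2.2]. The new density is $a+2\eta^2(1-2a)$.

For each factor write $y_i=c_i+c_i'$ and $E_i=2c_ic_i'$ with $c_i,c_i'\ge0$, which is possible by Mantel's theorem. Let $b_1,\dots,b_m$ be the positive numbers among the $c_i$ and $c_i'$. By (2.2),
$$\sum b_j=1,\qquad e=1-\sum b_j^2,\qquad t=3e-2+2\sum b_j^3 .$$
By the observation, $(b_j)$ is a local minimizer of $\sum b_j^3$ subject to the first two equations.

Consider three coordinates $b_1\ge b_2\ge b_3$, not all equal (compare [Nik11]). Fixing their sum and their sum of squares confines them to a circle. On it, the sum of cubes has the form $C_1+C_2\cos3\theta$ with $C_2>0$, and its local minima are exactly the points where the two largest coordinates agree. So $b_1=b_2$ for every such triple. Thus all the $b_j$ are equal except possibly for one smaller one, and $t=h(e)$. This proves Theorem 2.1.

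## 5 Proof of Theorem 1.2

Mixing a graphon of edge density $e$ with the constant $e$ preserves the edge density and moves the triangle density continuously to $e^3$. By concavity it does not decrease the entropy. Hence $s>0$ in the interior of $\mathcal R$. Moreover, if $t<e^3$, a maximizer has the largest entropy among all graphons with edge density $e$ and triangle density *at most* $t$. If $t>e^3$, the same holds with *at least*.

From now on, $W$ is a maximizer for some $(e,t)\in\mathcal R^\circ$. In particular $|F|>0$, and $W$ is not constant.

**Claim 5.1.** *The kernel $k$ is not a.e. constant on $F$.*

**Proof.** Suppose that $k=\lambda$ on $F$. If $F$ had full measure, the operator $W^2$ would have constant kernel and $W$ would be constant. So $W\in\{0,1\}$ on a set of positive measure.

Assume first that $t<e^3$. We use the infinite slope of $H$ at $0$ and $1$, as in [KRRS17a], in the following form.

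(P) There is no family of perturbations $W_\eta$ of $W$, of size $o(1)$ as $\eta\downarrow0$ and $\{0,1\}$-valued on sets of measure bounded below, such that
$$e(W_\eta)=e+O(\eta),\qquad\Lambda(W_\eta)\le\Lambda(W)-\eta,\qquad S(W_\eta)\ge S(W)-O(\eta).$$

To see this, restore $e$ by a change of size $O(\eta)$ on a fixed part of $F$ where $W$ is bounded away from $0$ and $1$. This alters $\Lambda$ by $o(\eta)$, so the triangle density is now at most $t-\eta/2$. Then mix with the constant $e$, with weight a small multiple of $\eta$. The triangle density stays below $t$, while the entropy gains $\Omega(\eta\log(1/\eta))$. This contradicts maximality.

Conditions (C1) and (C2) follow from (P), and they give $0<\lambda<1$. Suppose that an admissible pair violates (C3). If $U$ moves some values away from $0$ or $1$, the entropy gains $\Omega(\varepsilon\log(1/\varepsilon))$, and restoring $e$ gives a contradiction. Otherwise both signs of $\varepsilon$ are allowed. Choose the sign for which the entropy does not decrease to first order, and apply (P) with $\eta$ of order $\varepsilon^2$. So (C3) holds.

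Put $\rho=1-\lambda$ and decompose $W$ as in (‡). Inside a factor of measure $y$ we have $k\ge1-y$. So a factor with $y\le\rho$ either is independent, or is triangle-free with $y=\rho$ and has only threshold edges.

*Step 1: every factor of measure $y>\rho$ is a constant $p\in(0,1)$, with $\rho=y(1-p^2)$.*

The normalized factor $V$ inherits (C1)–(C3) with the parameter $1-\rho/y\in(0,1)$. If $V$ is constant, the assertion follows from (C1), since the constant $1$ is a join. Otherwise Lemma 3.1 gives $|L|=1$ for $V$. We derive a contradiction.

Suppose that $V$ is not $\{0,1\}$-valued. We show that its threshold pairs with $V=1$ form a null set. If not, take a set $B$ of such pairs, and a set $B'$ of pairs on which $V$ is bounded away from $0$ and $1$. Choose both of positive measure, each lying between two disjoint independent sets. Decrease $V$ on $B$ and increase it on $B'$, preserving the edge density.

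No triangle has two edges in $B$ or two in $B'$, and the mixed terms are non-positive. So the triangle density does not increase, while the entropy does. This is impossible. Hence all threshold edges of $V$ have $0<V<1$, and by (3.1) no triangle contains two of them. Lemma 3.2 now shows that $V$ is a join, a contradiction.

Suppose that $V$ is $\{0,1\}$-valued. It is a maximizer of entropy zero, so its densities lie on the boundary of $\mathcal R$. On the lower boundary it is a join: use Claim 4.1 if it has triangles, and Lemma 3.2 if it does not. On the upper boundary, equality in $t(V)\le\|V\|_2^3$ makes $V$ a clique together with isolated vertices, which contradicts $|L|=1$.

*Step 2: there is no factor of measure greater than $\rho$.*

Otherwise let $P$ be a largest factor, with measure $y$ and value $p$. Suppose that another factor $B$ has $|B|<y$. Move mass $\varepsilon$ uniformly from $B$ to $P$, and adjust $p$ to restore $e$. By (C1) and (C2), $t$ changes by $O(\varepsilon^2)$. Applying (4.1) inside $P$, with $\gamma$ of order $\varepsilon^{2/3}$, brings the triangle density below $t$ at an entropy cost $O(\varepsilon^{4/3})$.

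Put $\omega(w)=H(w)+H'(p)(1-w)$. Then $\omega(1)=0$ and $\omega\le\omega(p)=-\log p$. At fixed edge density, $S$ and $\iint\omega(W)$ differ by a constant. So the total change of entropy is
$$2\varepsilon\Big(y\,\omega(p)-\frac1{|B|}\iint_{B\times B}\omega(W)\Big)+O(\varepsilon^{4/3}),$$
which is positive for small $\varepsilon$. This is impossible.

So all factors have measure $y$ and value $p$. There are at least two, because $W$ is not constant. By (2.2), a constant factor contributes
$$2y^3-3yE+E^3/y^3-3\rho(y^2-E)$$
to $\Lambda$. At $E=py^2$, the Hessian of this expression in $(y,E)$ has determinant
$$36p(1+p^2+2p^3)-9(1+3p^2)^2=-9(1-p)^4<0 .$$
Perturb two factors in opposite directions along a negative direction of this Hessian. Then $e$ and $S$ change by $O(\varepsilon^2)$, while $\Lambda$ decreases by $\Omega(\varepsilon^2)$. This contradicts (P).

*Step 3: conclusion for $t<e^3$.*

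All factors are now triangle-free. Some factor $Y$ is not $\{0,1\}$-valued. It has measure $\rho$, and we write its edge integral as $2cc'$ with $c+c'=\rho$ and $c\ge c'>0$.

By (C2), $\Lambda$ is stationary under changes of the measures of the factors. By (2.2), this means that $6y_i^2-3E_i-6\rho y_i$ is the same for all factors. So every independent factor has measure $c$ or $c'$, and every other factor has the same measure and edge integral as $Y$.

If $c=c'$, then (2.2) gives $t=h(e)$. So let $c>c'$.

An independent factor of measure $c'$ cannot occur. Indeed, (C1) applied to its edges to $Y$ would bound the degrees inside $Y$ by $c'$, while their mean is $2cc'/\rho>c'$.

A second factor $Y'$ with edges cannot occur either. Take $\varphi=(1_Y-1_{Y'})/\rho$. Let $U$ increase $W$ on $F\cap Y^2$ and decrease it on the edges of $Y'$, each by total amount $M$. This pair is admissible, and (C3) reads $K(\varphi,\varphi)\le-2M$, which fails for large $M$.

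So again $t=h(e)$, contrary to $(e,t)\in\mathcal R^\circ$.

Finally, let $t>e^3$. Then (P) holds with $-\Lambda$ in place of $\Lambda$. Hence $W=1$ on $\{k>\lambda\}$, and typical rows *minimize* $\Psi$. The latter makes $W$ negative semidefinite on $L^2(F_x)$, so $F_x$ is independent. The set $L$ is now covered by countably many sets on which $W=1$, so $F_x\cap L$ is null.

Thus almost every $(x,y)\in F$ has both points outside $L$, and so $f_x=f_y$ as in Lemma 3.1. But then $W(y,z)=f_x(z)>0$ for typical $y,z\in F_x$, a contradiction. ∎

Radin and Sadun [RS24, Section 2] proved that a maximizer with the property in Claim 5.1 satisfies
$$W=\sigma(\alpha+\beta k)\quad\text{a.e.},\qquad\text{where }\sigma(u)=\frac1{1+\exp(-u)},\tag{5.1}$$
for some reals $\alpha,\beta$. Here $\beta\ne0$. So $W$ is bounded away from $0$ and $1$. Since $k$ is not constant, perturbations in $\operatorname{span}\{1,k\}$ realize all nearby pairs of densities.

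We can now prove that $s$ is continuous. It is upper semicontinuous, because the space of graphons is compact and $S$ is upper semicontinuous in the cut distance. Lower semicontinuity holds on $\mathcal R^\circ$ by the last remark, and on the curve $t=e^3$ by (4.1). On the upper boundary it holds because $s=0$ there.

On the lower boundary, [PR17] says that every graphon is a join of independent sets and a triangle-free factor with $y=c+c'$ and $E=2cc'$. By Mantel's theorem and concavity,
$$s(e,h(e))=\tfrac12y^2H(2E/y^2),$$
which is continuous in $e$. Since $s(e,t)\ge s(e,h(e))$ for $t\le e^3$, lower semicontinuity follows there too.

From now on, function spaces are complex. Every row of $W$ is a fixed point of
$$\Phi(f)=\sigma(\alpha+\beta Wf).$$
Let $f_0$ be a fixed point for which $\alpha+\beta Wf_0$ stays at positive distance from the poles of $\sigma$. The operator $W$ maps $L^2$ boundedly to $L^\infty$ and is compact on $L^2$. So $\Phi$ is holomorphic near $f_0$, with compact derivative.

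We apply the Lyapunov–Schmidt reduction. Choose a finite-rank orthogonal projection $\pi$ with $\|(1-\pi)D\Phi(f_0)\|\le1/4$. For small $z$ in the range of $\pi$, the contraction principle gives a unique solution $f=\chi(z)$ near $f_0$ of
$$f=f_0+z+(1-\pi)(\Phi(f)-f_0),$$
and $\chi$ is holomorphic. The fixed points near $f_0$ are exactly the points
$$f=\chi(z)\quad\text{with}\quad\pi\big(\Phi(\chi(z))-f_0\big)=z,\tag{5.2}$$
and then $z=\pi(f-f_0)$. The construction is stable under uniformly small holomorphic perturbations of $\Phi$.

We also use a standard fact [Chi89]: every non-isolated point of an analytic subset of $\mathbb C^m$ is the center of a non-constant holomorphic disc in that set.

**Claim 5.2.** *$W$ is a step function.*

**Proof.** The plan is to place the rows in a complex analytic set, and to show by the maximum principle that this set is discrete.

The rows are fixed points of $\Phi$, so they lie in a compact subset of $L^2$. Identifying points with their rows, we may assume that $\Omega$ is compact, that its measure has full support, and that $W$ is continuous. We must show that $\Omega$ is finite.

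*The second variation.* Put
$$J=\log\big(1+\exp(\alpha+\beta k)\big)=H(W)+W\cdot(\alpha+\beta k).$$
The functional $S+\alpha e+\beta t/3$ is stationary under changes of the values of $W$, and such changes can restore both densities. So its first variation in the measure vanishes:
$$2J(\varphi,1)=\beta\langle\varphi,\tau\rangle\qquad\text{whenever }\int\varphi=0.\tag{5.3}$$
Also, its second variation is non-positive along every $(\varphi,U)$ that preserves both densities to first order. By (2.1), this variation equals
$$J(\varphi,\varphi)+\beta\langle U,T\varphi\rangle+\beta\operatorname{tr}(WU^2)-\frac12\iint\frac{U^2}{W(1-W)} .$$
Let $M^\perp$ denote the component of a kernel $M$ orthogonal to $1$ and $k$. Taking $U=\gamma\beta(T\varphi)^\perp$ with small $\gamma>0$, we get a constant $c_0>0$ such that
$$J(\varphi,\varphi)+c_0\|(T\varphi)^\perp\|^2\le0\qquad\text{for all bounded real }\varphi\perp1,d,\tau.\tag{5.4}$$

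Thus $J$ has at most three positive eigenvalues. Mercer's theorem applies to $J$ after its positive part is removed. It gives $J(x,y)=[\xi_x,\xi_y]$, where
$$\xi_x=\big(\sqrt{|\kappa_i|}\,\phi_i(x)\big)_i\in\ell^2,\qquad[\xi,\eta]=\sum_i\operatorname{sgn}(\kappa_i)\,\xi_i\bar\eta_i .$$
Here $\kappa_i$ and $\phi_i$ are the non-zero eigenvalues and the orthonormal eigenfunctions of $J$, and $x\mapsto\xi_x$ is continuous. Let $\xi^+$ consist of the coordinates with $\kappa_i>0$.

For $\xi\in\ell^2$ define
$$g_\xi(y)=[\xi,\xi_y],\qquad f_\xi=1-\exp(-g_\xi),\qquad u_\xi=\alpha+\beta Wf_\xi .$$
Then $f_{\xi_x}=f_x$. The map $\xi\mapsto f_\xi\in L^2$ is entire, and it takes weakly convergent sequences to norm convergent ones.

*The hull.* Let $Z$ be the common zero set of all entire, weakly sequentially continuous functions on $\ell^2$ that vanish at every $\xi_x$. Applying this definition in each variable in turn, we obtain
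$$\exp[\xi,\eta]=1+\exp\big(\alpha+\beta\langle f_\xi,f_\eta\rangle\big)\qquad\text{for }\xi,\eta\in Z.\tag{5.5}$$
For $\xi\in Z$ this has three consequences.

(i) Taking $\eta=\xi_y$ shows that $f_\xi=\exp(u_\xi-g_\xi)$, and that $f_\xi$ is a fixed point of $\Phi$ to which (5.2) applies.

(ii) The real number $[\xi,\xi]=\log(1+\exp(\alpha+\beta\|f_\xi\|^2))$ is positive, so $\|\xi\|^2\le2\|\xi^+\|^2$.

(iii) By the same formula, $[\xi,\xi]$ is weakly sequentially continuous on $Z$, and hence so is $\|\xi\|$. Therefore closed bounded subsets of $Z$ are compact.

Next, put $\xi_\varphi=\int\varphi(x)\xi_x\,dx$. We have $|J(\varphi,\psi)|\le\|\xi_\varphi\|\,\|\xi_\psi\|$, so (5.3) and (5.4) imply that, for all bounded $\varphi$,
$$\|(T\varphi)^\perp\|\le C\big(\|\xi_\varphi\|+|\langle\varphi,1\rangle|+|\langle\varphi,d\rangle|\big).$$
So $(f_x\otimes f_x)^\perp$ is the image of $(\xi_x,1,\int f_x)$ under a fixed bounded linear map. This identity extends to $Z$ by the definition of $Z$, whence
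$$\|(f_\xi\otimes f_\xi)^\perp\|\le C\big(1+\|\xi\|+\|f_\xi\|\big)\qquad\text{for }\xi\in Z.\tag{5.6}$$

*Discs in the hull.* Fix $\xi_0\in Z$, take $\pi$ and $\chi$ for $f_0=f_{\xi_0}$, and put
$$z(\xi)=\big(\pi(f_\xi-f_0),\ \xi^+-\xi_0^+\big)\in\mathbb C^m.$$
For $\xi,\eta\in Z$ near $\xi_0$, continuity shows that $[\xi,\eta]$ is the principal logarithm of the right side of (5.5). By (5.2), the inner product $\langle\xi,\eta\rangle=2\langle\xi^+,\eta^+\rangle-[\xi,\eta]$ is therefore a convergent power series in $z(\xi)$ and $\overline{z(\eta)}$. Rescale $z$ so that its coefficients are absolutely summable.

Let $\mathbf m(z)\in\ell^2$ be the vector of all monomials in $z$. For points $\xi_j\in Z$ near $\xi_0$ and scalars $a_j$, we get
$$\Big\|\sum a_j\xi_j\Big\|\le C\Big\|\sum a_j\mathbf m(z(\xi_j))\Big\|.$$
So there is a bounded linear map $A$ with $\xi=A\mathbf m(z(\xi))$ for all $\xi\in Z$ near $\xi_0$. Thus a neighborhood of $\xi_0$ in $Z$ is the injective holomorphic image of a neighborhood of $0$ in the analytic set
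$$\{\zeta:\ A\mathbf m(\zeta)\in Z,\ z(A\mathbf m(\zeta))=\zeta\}.$$

Let $Z'$ be the closed set of non-isolated points of $Z$. We have shown that every point of $Z'$ is the center of a non-constant holomorphic disc in $Z'$.

*Growth.* Let $\mathcal V$ be the set of unit vectors $v\in L^2$ with $v\otimes v\in\operatorname{span}\{1,k\}$. It is compact, because $v\otimes v$ determines $v$ continuously up to sign.

We have $Wv\ne0$ for $v\in\mathcal V$. Otherwise, applying the operator $v\otimes v=a+bk$ to $\bar v$ would show that $v$ is constant, and then $Wv=vd\ne0$.

So we can choose finitely many bounded functions $w_j\ge0$ of integral $1$ with two properties. Their span contains each $\phi_i$ with $\kappa_i>0$, and no $v\in\mathcal V$ has $\int w_jWv=0$ for all $j$.

Let $G(\xi)=(G_1,\dots,G_n)$ list the numbers $\int w_jg_\xi$ and $\int w_j(g_\xi-u_\xi)$, and let $|G|=\max_i|G_i|$. By (ii), $\|\xi\|\le C|G(\xi)|$ on $Z$.

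We also have $\|f_\xi\|\le C(1+|G(\xi)|)$ on $Z$. If not, take a sequence along which $\|f_\xi\|/(1+|G|)\to\infty$. By (5.6), a subsequence of $f_\xi/\|f_\xi\|$ converges to some $v\in\mathcal V$. Since $|\int w_ju_\xi|\le2|G|$ and $\beta\ne0$, we get $\int w_jWv=0$ for all $j$, a contradiction.

Finally, $\operatorname{Re}g_\xi=-\log|1-f_\xi|$ and $\operatorname{Re}(g_\xi-u_\xi)=-\log|f_\xi|$. Jensen's inequality therefore gives
$$\operatorname{Re}G_i(\xi)\ge-C\log\big(2+|G(\xi)|\big)\qquad\text{for }\xi\in Z\text{ and all }i.\tag{5.7}$$

*The maximum principle.* Suppose that $\Omega$ is infinite. The points $\xi_x$ are distinct and form a compact set, so there is some $\xi_*\in Z'$. For large $R$, put $M=C\log(2+R)$. On the compact set $Z'\cap\{|G|\le R\}$ consider
$$\Theta=\prod_{i=1}^n\frac{M}{G_i+2M}.$$
By (5.7), $\Theta$ is holomorphic near this set and each factor has modulus at most $1$ on it. We have $|\Theta(\xi_*)|\ge3^{-n}$, whereas $|\Theta|\le M/(R-2M)<3^{-n}$ where $|G|=R$.

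So $|\Theta|$ attains its maximum only where $|G|<R$. Among the maximum points choose one of largest norm, and take a small non-constant disc in $Z'$ centered there. The function $\Theta$ is constant on the disc, so the disc consists of maximum points. But the norm of a non-constant holomorphic Hilbert-space-valued function has no interior maximum. This contradiction proves the claim. ∎

**Claim 5.3.** *For every compact $\mathcal K\subset\mathcal R^\circ$ there are $N$ and $\delta>0$ such that all maximizers over $\mathcal K$ have at most $N$ steps and take values in $[\delta,1-\delta]$.*

**Proof.** It suffices to show that every sequence $W_n$ of maximizers over $\mathcal K$ has a subsequence with boundedly many steps and bounded multipliers $(\alpha_n,\beta_n)$ in (5.1).

After relabeling and passing to a subsequence, $W_n\to W$ in the cut norm, and hence weakly in $L^2$. By the continuity of $s$, the limit $W$ is a maximizer and $S(W_n)\to S(W)$. Since $H''\le-4$ and $H'(W)$ is bounded, it follows that $W_n\to W$ in $L^2$. As $k$ is not constant, (5.1) now forces $(\alpha_n,\beta_n)\to(\alpha,\beta)$.

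So the corresponding maps $\Phi_n$ converge to $\Phi$ uniformly on a complex $L^2$-neighborhood of the $[0,1]$-valued functions. The rows of $W_n$ therefore approach the compact set of real fixed points of $\Phi$.

Each real fixed point is isolated among the complex ones. To prove this we use Ax's theorem [Ax71]: *if $u_1,\dots,u_m$, where $m\ge1$, are convergent power series in one variable that are linearly independent over $\mathbb Q$ modulo constants, then $\mathbb C(u_1,\dots,u_m,\exp u_1,\dots,\exp u_m)$ has transcendence degree at least $m+1$ over $\mathbb C$.*

By Claim 5.2, fixed points of $\Phi$ are constant on the finitely many steps of $W$. Their values satisfy $f_i=\sigma(u_i)$, where each $u_i$ is an affine function of the $f_j$. A non-isolated solution would lie on a non-constant holomorphic disc of solutions. Along this disc, let $u_1,\dots,u_m$ be a maximal subfamily that is independent over $\mathbb Q$ modulo constants; then $m\ge1$. Every $\exp u_i$ is algebraic over $\mathbb C(\exp u_1,\dots,\exp u_m)$. Hence so is every $f_i$, and so is every $u_i$. This contradicts Ax's theorem.

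Thus $\Phi$ has finitely many real fixed points. Near each of them, (5.2) is a square system of holomorphic equations with an isolated solution. The corresponding systems for $\Phi_n$ converge to it uniformly. By the multidimensional Rouché theorem [Chi89], they have boundedly many solutions nearby. So the $W_n$ have boundedly many distinct rows. ∎

Let $\mathcal K\subset\mathcal R^\circ$ be a closed rectangle, and take $N$ and $\delta$ from Claim 5.3. For $(e,t)\in\mathcal K$, the value $s(e,t)$ is the maximum of
$$\sum_{i,j\le N}y_iy_jH(p_{ij})$$
over probability vectors $(y_i)$ and symmetric matrices $(p_{ij})$ with entries in $[\delta,1-\delta]$, subject to two polynomial equations prescribing $e$ and $t$.

The function $H$ is analytic in a neighborhood of $[\delta,1-\delta]$. So $s|_{\mathcal K}$ and the set of optimal parameters are definable in the o-minimal structure $\mathbb R_{\rm an}$. This structure has definable choice and analytic cell decomposition [DM96]. We may therefore select a maximizer definably, and partition $\mathcal K$ into finitely many analytic cells on which its parameters, and hence $s$, are real-analytic. This completes the proof of Theorem 1.2.

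## References

[ARW26] J. Alvarado, J. Ramon and Y. Wang, *Constrained multi-relational graphons with maximum entropy*, arXiv:2607.22383.

[Ax71] J. Ax, *On Schanuel's conjectures*, Ann. of Math. 93 (1971), 252–268.

[Cal53] E. Calabi, *Isometric imbedding of complex manifolds*, Ann. of Math. 58 (1953), 1–23.

[Chi89] E. M. Chirka, *Complex Analytic Sets*, Kluwer, 1989.

[CV11] S. Chatterjee and S. R. S. Varadhan, *The large deviation principle for the Erdős–Rényi random graph*, European J. Combin. 32 (2011), 1000–1017.

[DM96] L. van den Dries and C. Miller, *Geometric categories and o-minimal structures*, Duke Math. J. 84 (1996), 497–540.

[KLPS20] J. Kim, H. Liu, O. Pikhurko and M. Sharifzadeh, *Asymptotic structure for the clique density theorem*, Discrete Anal. (2020), arXiv:1906.05942.

[KRRS17a] R. Kenyon, C. Radin, K. Ren and L. Sadun, *Multipodal structure and phase transitions in large constrained graphs*, J. Stat. Phys. 168 (2017), 233–258.

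[KRRS17b] R. Kenyon, C. Radin, K. Ren and L. Sadun, *The phases of large networks with edge and triangle constraints*, J. Phys. A 50 (2017), arXiv:1701.04444.

[KRRS18] R. Kenyon, C. Radin, K. Ren and L. Sadun, *Bipodal structure in oversaturated random graphs*, Int. Math. Res. Not. (2018), arXiv:1509.05370.

[Lov12] L. Lovász, *Large Networks and Graph Limits*, Amer. Math. Soc., 2012.

[LPS20] H. Liu, O. Pikhurko and K. Staden, *The exact minimum number of triangles in graphs with given order and size*, Forum Math. Pi 8 (2020), arXiv:1712.00633.

[Nik11] V. Nikiforov, *The number of cliques in graphs of given order and size*, Trans. Amer. Math. Soc. 363 (2011), 1599–1618.

[NRS23] J. Neeman, C. Radin and L. Sadun, *Typical large graphs with given edge and triangle densities*, Probab. Theory Related Fields 186 (2023), arXiv:2110.14052.

[NRS24] J. Neeman, C. Radin and L. Sadun, *Existence of a symmetric bipodal phase in the edge-triangle model*, J. Phys. A 57 (2024), 095003.

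[PR17] O. Pikhurko and A. Razborov, *Asymptotic structure of graphs with the minimum number of triangles*, Combin. Probab. Comput. 26 (2017), 138–160.

[Raz07] A. Razborov, *Flag algebras*, J. Symbolic Logic 72 (2007), 1239–1282.

[Raz08] A. Razborov, *On the minimal density of triangles in graphs*, Combin. Probab. Comput. 17 (2008), 603–618.

[Rei16] C. Reiher, *The clique density theorem*, Ann. of Math. 184 (2016), 683–707.

[RS13] C. Radin and L. Sadun, *Phase transitions in a complex network*, J. Phys. A 46 (2013), 305002.

[RS24] C. Radin and L. Sadun, *Emergence in graphs with near-extreme constraints*, arXiv:2411.14556.
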